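# A short proof that bounded independence fools Gaussian polynomial threshold functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kane proved that $k$-independent Gaussians fool degree-$d$ polynomial threshold functions with error $O(\epsilon)$ for some $k=O_d(\epsilon^{-2^{O(d)}})$. We give a proof of about one page, based on a polynomial partition of unity, which yields $k=O((d/\epsilon)^{4d+7})$. An optional last section improves this to $k=O(d^3\epsilon^{-2}\log^5(d/\epsilon))$.

## 1. Introduction

Throughout, $Y$ is a standard Gaussian vector in $\mathbb R^n$, and an unsubscripted $O(\cdot)$ hides only absolute constants. A random vector $X$ *matches $k$ moments* if $\mathbb E h(X)=\mathbb E h(Y)$ for every polynomial $h$ of degree at most $k$. Every $k$-independent family of standard Gaussians matches $k$ moments, since a monomial of degree at most $k$ involves at most $k$ coordinates.

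### Previous results

Diakonikolas, Gopalan, Jaiswal, Servedio and Viola [DGJSV] showed that $\tilde O(\epsilon^{-2})$-independence fools halfspaces on the cube. Diakonikolas, Kane and Nelson [DKN] treated degree 2, with $k=O(\epsilon^{-8})$ for Gaussians.

For general $d$, Kane [K1] obtained $k=O_d(\epsilon^{-4d\cdot 7^d})$. Besides Gaussian anticoncentration, his proof uses:

- Latała's moment estimates and a decoupling theorem;
- a recursive structure theorem for multilinear polynomials;
- Fourier mollification at several scales, with a blockwise Taylor estimate;
- a reduction from general to multilinear polynomials.

Slot, Tiegel and Wiedmer [STW] extended that argument to approximate moment matching. The generators of [K2, OST, KM] have better parameters, but they are sums of many independent bounded-independence vectors. Their analyses do not cover an arbitrary $k$-independent family.

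For general $d$, Kane's proof is the simplest and his bound the best that I know of. This account is from memory, as I could not search the literature.

### What is new

**Theorem 1.** *Let $d\ge1$ and $0<\epsilon\le 1/2$. There is $k=O((d/\epsilon)^{4d+7})$ such that, for every $n$, every $X$ matching $k$ moments, and every real polynomial $p$ of degree at most $d$,*
$$|\mathbb E\operatorname{sgn}p(X)-\mathbb E\operatorname{sgn}p(Y)|=O(\epsilon).$$

This contains the main theorem of [K1], which is trivial for $\epsilon>1/2$. It also answers the question asked there of whether $k=O_d(\epsilon^{-\mathrm{poly}(d)})$ suffices. **The whole proof is Section 3.** It uses none of the ingredients in the list above.

The method also comes within a factor $O(d\log^5(d/\epsilon))$ of the bound $d^2\epsilon^{-2}$ conjectured in [K1].

**Theorem 2.** *Theorem 1 holds with $k=O(d^3\epsilon^{-2}\log^5(d/\epsilon))$.*

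### The idea

Cut space into thin slices $\{p\approx s_i\}$ with $s_i>0$, and one remaining piece that is essentially $\{p\le0\}$. Replace the indicators of the pieces by low-degree polynomials $q_i$ that still sum to 1.

The statement "$q_i$ lives where $p\approx s_i$" can be expressed as "$(1-p/s_i)^2q_i^2$ has small expectation". This concerns only low-degree moments, so it passes from $Y$ to $X$. With $N$ slices of width proportional to $1/N$, the total error is proportional to $\sqrt N/N$, which tends to zero.

Bounding probabilities by polynomial majorants goes back to Chebyshev and Markov; see [B] for its use with bounded independence. Approximating indicators through the noise operator and Hermite truncation is also standard; see [KOS]. I have not seen the two combined as in Lemma 3.

## 2. Three standard facts

These facts concern only the true Gaussian distribution. For a function $g$ on $\mathbb R^n$, write $\|g\|_s=(\mathbb E|g(Y)|^s)^{1/s}$. We use the same notation for the $L^s$ norm of a random variable.

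**(F1) Hermite expansion** [O, Chapter 11]. Every $g$ with $\|g\|_2<\infty$ has an orthogonal Hermite expansion $g=\sum_{j\ge0}g^{=j}$, where $g^{=j}$ is a polynomial of degree at most $j$. For a polynomial of degree $d$, the expansion stops at $j=d$. Given $t>0$, let
$$Y'=e^{-t}Y+\sqrt{1-e^{-2t}}\,Z,$$
where $Z$ is an independent copy of $Y$. Then $Y'$ is a standard Gaussian, and
$$Tg(y):=\mathbb E[g(Y)\mid Y'=y]=\sum_{j\ge0}e^{-tj}g^{=j}(y).$$
In particular, if $\deg p\le d$, then
$$\|p(Y')-p(Y)\|_2^2=2\sum_{j\le d}(1-e^{-tj})\|p^{=j}\|_2^2\le 2dt\,\|p\|_2^2. \tag{1}$$

**(F2) Hypercontractivity** (Nelson; see [J, Chapter 5]). If $h$ is a polynomial of degree at most $j$ and $s\ge2$ is real, then $\|h\|_s\le(s-1)^{j/2}\|h\|_2$.

**(F3) Anticoncentration** [CW, Theorem 8]. There is an absolute constant $C_0\ge1$ such that, for every nonzero real polynomial $h$ of degree at most $j$, with $j\ge1$, and every $b>0$,
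$$\Pr[|h(Y)|\le b]\le C_0\,j\,(b/\|h\|_2)^{1/j}.$$

## 3. The proof

**Lemma 3.** *Let $m,D\ge1$ be integers, let $0<t\le1$, and let $Y'$ be as in (F1). Let $A_0,\dots,A_N$ be a Borel partition of $\mathbb R^n$. Let $W_1,\dots,W_N$ be polynomials of degree at most $D$, each at least 1 on a Borel set $S$. If $X$ matches $2(m+D)$ moments, then*
$$\sqrt{\Pr[X\in S]}\le\sqrt{\Pr[Y\in A_0]}+\sum_{i=1}^N\|W_i(Y')\mathbf 1_{A_i}(Y)\|_2+\tau\sum_{i=1}^N\|W_i\|_2,$$
*where $\tau=(6D/t)^{2D}e^{-mt/2}$.*

*Proof.* For $0\le i\le N$, define the polynomial
$$q_i=\sum_{j\le m}e^{-tj}(\mathbf 1_{A_i})^{=j}.$$
The indicators sum to 1, so by linearity $\sum_iq_i=1$ identically. Hence, at every point of $\mathbb R^n$,
$$\mathbf 1_S\le |q_0|+\sum_{i=1}^N|W_iq_i|.$$
Evaluate at $X$ and apply the triangle inequality in $L^2$. The polynomials $q_0^2$ and $(W_iq_i)^2$ have degree at most $2(m+D)$, so their expectations under $X$ and $Y$ agree. Thus
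$$\sqrt{\Pr[X\in S]}\le\|q_0\|_2+\sum_{i=1}^N\|W_iq_i\|_2. \tag{2}$$
This is the only use of $X$. It remains to bound the Gaussian norms on the right.

By orthogonality, $\|q_0\|_2\le\|\mathbf 1_{A_0}\|_2=\sqrt{\Pr[Y\in A_0]}$.

Now fix $i\ge1$, and write $W=W_i$ and $g=\mathbf 1_{A_i}$. Since $q_i=Tg-\sum_{j>m}e^{-tj}g^{=j}$,
$$\|Wq_i\|_2\le\|W\cdot Tg\|_2+\sum_{j>m}e^{-tj}\|Wg^{=j}\|_2. \tag{3}$$
Conditional expectation is a contraction in $L^2$, so
$$\|W\cdot Tg\|_2=\big\|\mathbb E[W(Y')g(Y)\mid Y']\big\|_2\le\|W(Y')g(Y)\|_2.$$
By Hölder's inequality, (F2), and $\|g^{=j}\|_2\le1$,
$$\|Wg^{=j}\|_2\le\|W\|_{2j+2}\,\|g^{=j}\|_{2+2/j}\le(2j+1)^{D/2}(1+2/j)^{j/2}\|W\|_2\le e\,(3j)^{D/2}\|W\|_2.$$
Since $j\le(D/t)e^{tj/D}$, the sum in (3) is at most
$$e\,(3D/t)^{D/2}\|W\|_2\sum_{j>m}e^{-tj/2}\le\frac{2e}{t}(3D/t)^{D/2}e^{-mt/2}\|W\|_2\le\tau\|W\|_2.$$
Substituting these bounds into (2) proves the lemma. ∎

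**Proof of Theorem 1.** The case $p=0$ is trivial, so scale $p$ to have $\|p\|_2=1$. It suffices to prove
$$\Pr[p(X)\le0]\le\Pr[p(Y)\le0]+O(\epsilon). \tag{4}$$
Indeed, $\Pr[p(Y)=0]=0$, so (4) gives
$$\mathbb E\operatorname{sgn}p(X)\ge1-2\Pr[p(X)\le0]\ge\mathbb E\operatorname{sgn}p(Y)-O(\epsilon),$$
and (4) for $-p$ gives the matching upper bound.

Set
$$\delta=(\epsilon/d)^d,\qquad N=\lceil\delta^{-2}\epsilon^{-4}\rceil,\qquad w=\frac1{\epsilon N},\qquad t=\frac{w^2}{2d}.$$
For $1\le i\le N$, let
$$s_i=\delta+(i-1)w,\qquad A_i=\{s_i\le p<s_i+w\},\qquad W_i=1-p/s_i,$$
and let $A_0$ be the rest of $\mathbb R^n$. Each $W_i$ is at least 1 on $S=\{p\le0\}$. We apply Lemma 3 with $D=d$ and bound its three terms.

*First term.* On $A_0$, either $p<\delta$ or $p>1/\epsilon$. By (F3) and Chebyshev's inequality,
$$\Pr[Y\in A_0]\le\Pr[p(Y)\le0]+C_0\epsilon+\epsilon^2. \tag{5}$$

*Second term.* Let $V=(w+|p(Y')-p(Y)|)/\delta$. By (1), $\|V\|_2\le2w/\delta$. If $Y\in A_i$, then $|W_i(Y')|=|s_i-p(Y')|/s_i\le V$. By Cauchy–Schwarz and the disjointness of the $A_i$, the second term is at most
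$$\sum_{i=1}^N\|V\mathbf 1_{A_i}(Y)\|_2\le\sqrt N\,\|V\|_2\le\frac{2}{\epsilon\delta\sqrt N}\le2\epsilon.$$

*Third term.* Since $\|W_i\|_2\le2/\delta$, this term is at most $\epsilon$ when
$$m=\left\lceil\frac2t\left(2d\ln\frac{6d}{t}+\ln\frac{2N}{\delta\epsilon}\right)\right\rceil.$$

Lemma 3 now gives $\sqrt{\Pr[p(X)\le0]}\le\sqrt{\Pr[Y\in A_0]}+3\epsilon$. Squaring and using (5) proves (4).

Finally, $1/t\le8d\,\delta^{-4}\epsilon^{-6}$, so the number of moments used is
$$k=2(m+d)=O\big(d^3\delta^{-4}\epsilon^{-6}\log(d/\epsilon)\big)=O\big((d/\epsilon)^{4d+7}\big).\qquad∎$$

This completes the proof of Kane's theorem.

## 4. Optional: a polynomial bound

The exponent above depends on $d$ because we made $|p(Y')-p(Y)|$ small compared with $\delta$. It is enough to make it small compared with $|p(Y)|$.

The next lemma does this. It is a form of the local hyperconcentration phenomenon of [OST, KM]. We give a direct proof using random rotations, an idea applied to threshold functions in [K3]. Put
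$$L=1+\ln(d/\epsilon),\qquad K=dL/\epsilon.$$

**Lemma 4.** *Let $p\neq0$ have degree at most $d$, let $r\ge1$, and let $\theta=1/(144C_0K\sqrt r)$. There is a set $G$ with $\Pr[Y\notin G]\le8\epsilon$ such that, for every $y\in G$,*
$$\|p(y\cos\theta+Z\sin\theta)-p(y)\|_{2r}\le|p(y)|/4.$$

*Proof.* For $y,z\in\mathbb R^n$ with $p(y)\ne0$, define
$$Q(\zeta)=\zeta^d\,p\Big(\frac{\zeta+\zeta^{-1}}2\,y+\frac{\zeta-\zeta^{-1}}{2\mathrm i}\,z\Big)=\sum_{j=0}^{2d}c_j(y,z)(\zeta-1)^j.$$
This is a polynomial in $\zeta$, and $c_0=p(y)$. The factor multiplying $z$ vanishes at $\zeta=1$, so $c_j$ has degree at most $j$ in $z$.

Let $\zeta_\ell$ be the roots of $Q$, with multiplicity. There are at most $2d$ of them. Put $R(y,z)=\sum_\ell|1-\zeta_\ell|^{-1}$. Expanding $Q(1+u)=p(y)\prod_\ell\big(1+u/(1-\zeta_\ell)\big)$ gives
$$|c_j(y,z)|\le|p(y)|\,R(y,z)^j/j!. \tag{6}$$

*Step 1: $R$ is usually at most $K$.* The rotation
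$$(y,z)\mapsto(y\cos\phi+z\sin\phi,\;z\cos\phi-y\sin\phi)$$
preserves the law of $(Y,Z)$ and multiplies every root by $e^{-\mathrm i\phi}$. So $R(Y,Z)$ has the same law as $\sum_\ell\xi_\ell$, where $\xi_\ell=|e^{\mathrm i\phi}-\zeta_\ell|^{-1}$ and $\phi$ is an independent uniform angle.

Condition on the roots. A disc of radius $1/v$ contains at most a $1/v$ fraction of the unit circle, so $\Pr[\xi_\ell>v]\le1/v$. Hence $\Pr[\xi_\ell>d/\epsilon]\le\epsilon/d$ and $\mathbb E\min(\xi_\ell,d/\epsilon)\le L$. A union bound and Markov's inequality give
$$\Pr[R(Y,Z)>K]\le2\epsilon+2dL/K=4\epsilon.$$
Let $G$ be the set of $y$ with $p(y)\ne0$ and $\Pr[R(y,Z)\le K]\ge1/2$. By Markov's inequality, $\Pr[Y\notin G]\le8\epsilon$.

*Step 2: from probability to moments.* Fix $y\in G$ and $j\ge1$. By (F3), a real polynomial $h$ of degree at most $j$ with $\Pr[|h(Z)|\le b]\ge1/2$ satisfies $\|h\|_2\le(2C_0j)^jb$. By (6), this applies to the real and imaginary parts of $c_j(y,\cdot)$ with $b=|p(y)|K^j/j!$. Using (F2) and $j^j/j!\le e^j$, we obtain
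$$\|c_j(y,Z)\|_{2r}\le2(2r)^{j/2}(2eC_0K)^j|p(y)|\le(16C_0K\sqrt r)^j|p(y)|=(9\theta)^{-j}|p(y)|.$$
Now $p(y\cos\theta+z\sin\theta)=e^{-\mathrm id\theta}Q(e^{\mathrm i\theta})$, and $|e^{\mathrm i\alpha}-1|\le|\alpha|$ for real $\alpha$. So the norm in the statement is at most
$$\Big(d\theta+\sum_{j\ge1}9^{-j}\Big)|p(y)|\le|p(y)|/4.\qquad∎$$

**Proof of Theorem 2.** Again it suffices to prove (4) when $\|p\|_2=1$. Keep $\delta=(\epsilon/d)^d$, and set
$$N=\Big\lceil\log_2\frac1{\delta\epsilon}\Big\rceil=O(dL),\qquad r=\lceil4\ln(N/\epsilon)\rceil=O(L).$$
Take $\theta$ and $G$ from Lemma 4, and define $t$ by $e^{-t}=\cos\theta$. Then $Y'=Y\cos\theta+Z\sin\theta$. Also $\theta^2/2\le t\le1$, so $1/t=O(d^2L^3\epsilon^{-2})$.

For $1\le i\le N$, let
$$s_i=2^i\delta,\qquad A_i=G\cap\{s_i/2\le p<s_i\},\qquad W_i=(1-p/s_i)^r,$$
and let $A_0$ be the rest of $\mathbb R^n$. Apply Lemma 3 with $S=\{p\le0\}$ and $D=dr$.

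*First term.* The bound (5) holds with an additional $8\epsilon$ for the complement of $G$.

*Second term.* For $y\in A_i$, Lemma 4 gives
$$\|1-p(y\cos\theta+Z\sin\theta)/s_i\|_{2r}\le\tfrac12+\tfrac14.$$
Hence $\|W_i(Y')\mathbf 1_{A_i}(Y)\|_2\le(3/4)^r\le\epsilon/N$, and the second term is at most $\epsilon$.

*Third term.* By (F2),
$$\|W_i\|_2=\|1-p/s_i\|_{2r}^r\le\big((2r)^{d/2}\cdot2/\delta\big)^r=e^{O(dL^2)}.$$
Also $(6D/t)^{2D}=e^{O(dL^2)}$. So the third term is at most $\epsilon$ for some $m=O(dL^2/t)$.

Squaring as before proves (4), with $k=2(m+D)=O(d^3\epsilon^{-2}L^5)$. ∎
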